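\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\delb}{\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Vol}{\mathrm{Vol}\,}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Gaussian localization in geometric quantization]{Gaussian localization in geometric quantization --- the case of arbitrary collapse under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study K\"ahler quantization assuming only that the Ricci curvature is bounded below.
We show that holomorphic sections decay like a Gaussian, up to the curvature scale, away from a locally defined set of Bohr-Sommerfeld points.
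The constants depend only on the dimension, and neither non-collapsing nor a fibration is assumed.
We deduce a basis of theta functions, and the compact convergence of the quantum Hilbert spaces along a subsequence of any family of bounded degree.
For an adiabatic limit along a Lagrangian fibration with arbitrary singularities, we show that each fiber carries at most one quantum state.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper continues the study of geometric quantization through the convergence of metric measure spaces, begun by Hattori and Yamashita \cite{H1,HY}.
Their method has been applied to non-singular Lagrangian fibrations \cite{HY}, toric manifolds \cite{HY2} and $K3$ surfaces \cite{H2}, each time using an explicit model of the degenerating metrics.
We show that the localization and the convergence of the quantum Hilbert spaces follow from a lower Ricci bound alone.

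Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n$, and let $(L,\nabla,h)$ be a prequantum line bundle, so that $F^\nabla=-\sqrt{-1}\omega$.
A compatible complex structure $J$ determines a K\"ahler metric $g$ and the quantum Hilbert space $H^0(X_J,L^k)$.
A Lagrangian fibration $\mu\colon X\to B$ determines another quantum Hilbert space, with one dimension for each fiber on which $L^k$ has a nonzero parallel section.
These are the Bohr-Sommerfeld fibers, and we write $B_k\subset B$ for the corresponding set.
The equality
\begin{equation}\label{eq:count}
\dim H^0(X_J,L^k)=\#B_k
\end{equation}
holds in many cases, for instance for non-singular fibrations when the higher cohomology vanishes \cite{An,FFY}.

One would like to explain \eqref{eq:count} by showing that holomorphic sections concentrate on these fibers as $J$ degenerates.
Besides the papers above, this was done by explicit formulas for abelian varieties, toric varieties and flag manifolds \cite{BMN,BFMN,HK}.
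For one-parameter degenerations of Calabi-Yau manifolds, Li \cite{Li1} determined the leading term of the Ricci-flat potentials.
His work \cite{Li2}, with that of Blum and Liu \cite{BL}, gives a special Lagrangian fibration on most of a maximal degeneration.
The balanced metrics of degenerating hypersurfaces are treated in \cite{BHJMM}.
In the opposite, volume non-collapsed, situation there is a general theory.
The partial $C^0$ estimate of Donaldson and Sun \cite{DS}, extended to a lower Ricci bound by Liu and Sz\'ekelyhidi \cite{LS}, says that the sections are spread over all of $X$.
Our purpose is to describe where the sections live when no assumption on the collapsing is made.

We now state the results. Throughout we assume
\begin{equation}\label{eq:ric}
\Ric_g\ge-\kappa g,\qquad \kappa\ge0,\qquad k\ge 10^5n\kappa ,
\end{equation}
so that every $k\ge1$ is allowed if $\Ric_g\ge0$.
The letters $c,C$ denote positive constants depending only on $n$, and $C_N$ may also depend on $N$.
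Put
\[
V_k(x)=\Vol B(x,k^{-1/2}),\qquad K_k(x)=\sum_j|s_j(x)|^2,\qquad \delta_\kappa(t)=t\min\{t,\kappa^{-1/2}\},
\]
where $(s_j)$ is an orthonormal basis of $H^0(X_J,L^k)$. Thus $\delta_0(t)=t^2$.

We need a notion of Bohr-Sommerfeld point that does not refer to a fibration.
Call $x\in X$ a {\it metric Bohr-Sommerfeld point of level $k$} if $L^k$ has a nonzero Lipschitz section $\varphi$, supported in $B(x,R_0k^{-1/2})$, with
\[
\|\nabla\varphi\|_{L^2}^2\le\left(n+\tfrac14\right)k\,\|\varphi\|^2_{L^2}.
\]
Here $R_0=R_0(n)$ is fixed in Lemma \ref{lem:compare}.
The set $\cB_k$ of these points is defined by a local condition on $g$ and $\nabla$.
In the situation of \cite{HY} such a section exists only near a Bohr-Sommerfeld fiber, which explains the name.
The main theorem is the following.

\begin{thm}\label{thm:main}
Under \eqref{eq:ric} the following hold.
\begin{enumerate}
\item For every $x\in X$,
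\[
V_k(x)K_k(x)\le C\exp\left(-ck\,\delta_\kappa(d(x,\cB_k))\right).
\]
\item If $d(x,\cB_k)+k^{-1/2}\le R\le\kappa^{-1/2}$, then the mean of $\log(V_kK_k)$ over $B(x,R)$ is at least $-CkR^2$.
\item If $\nu_k$ is the largest cardinality of a $k^{-1/2}$-separated subset of $\cB_k$, then
\[
C^{-1}\nu_k\le\dim H^0(X_J,L^k)\le C\nu_k .
\]
\end{enumerate}
\end{thm}

For $\Ric_g\ge0$, this says that $1+|\log(V_kK_k)|$ is comparable to $1+k\,d(\cdot,\cB_k)^2$, from below pointwise and from above in the mean.
Item (3) is a form of \eqref{eq:count} valid on every such manifold.

Next we select exactly $N=\dim H^0(X_J,L^k)$ points.
Suppose $N\ge1$, and let $(b_1,\dots,b_N)\in X^N$ be a {\it Fekete configuration}, that is, a maximum point of $|\det(s_i(b_j))|$.
Let $\theta_j$ be the holomorphic section, unique up to a phase, with $|\theta_j(b_i)|=\delta_{ij}$.
These sections behave like classical theta functions.

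\begin{thm}\label{thm:theta}
Under \eqref{eq:ric} the following hold.
\begin{enumerate}
\item The points $b_j$ lie in $\cB_k$, and every point of $\cB_k$ is within distance $Ck^{-1/2}\log(2N)$ of one of them.
\item The holonomy of $L^k$ along a loop of length $\ell$ based at $b_j$ differs from $1$ by at most $C\sqrt k\,\ell$.
\item $|\theta_j(x)|^2\le C_N\exp\left(-cN^{-2}k\,\delta_\kappa(d(b_j,x))\right)$ for every $x\in X$.
\item If $\kappa=0$, then
\[
cN^{-2}k\,d(b_i,b_j)^2-C_N\le-\log\sup_X|\theta_i\theta_j|^2\le Ck\,d(b_i,b_j)^2 .
\]
\end{enumerate}
\end{thm}

By (4), the norms on the section ring determine the distances between the $b_j$ up to constants.

We turn to convergence.
Let $S$ be the unit circle bundle of $L$, with its connection metric $\hat g$.
Sections of $L^k$ are the functions of weight $k$ on $S$, and on them $\Delta_{\delb}^k=\frac12(\Delta_{\hat g}-k^2-nk)$.
The right hand side makes sense on any $S^1$-equivariant measured Gromov-Hausdorff limit of such bundles.

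\begin{thm}\label{thm:conv}
Let $(X_i,\omega_i,J_i,L_i)$ be any sequence satisfying \eqref{eq:ric} with the same $n,\kappa,k$, and with $\dim H^0(X_i,L_i^k)=N\ge1$.
After passing to a subsequence, the Fekete points split into clusters $a\in I$ of bounded diameter, whose mutual distances tend to infinity.
The circle bundles, pointed over the cluster $a$ and with renormalized measure, converge to a space $S^a_\infty$.
The orthogonal projections $P_i$ onto $H^0(X_i,L_i^k)$ satisfy
\[
P_i\longrightarrow\bigoplus_{a\in I}P^a\quad\text{compactly}
\]
in the sense of Kuwae-Shioya \cite{KS}, where $P^a$ is the projection onto the kernel of the limit operator on $S_\infty^a$.
The rank of $P^a$ is the number of Fekete points in the cluster $a$.
\end{thm}

This extends the convergence of the K\"ahler quantum Hilbert spaces in \cite[Section 6.1]{HY} to arbitrary families.
In particular it applies to every sequence of polarized Calabi-Yau manifolds of bounded degree, whatever the type of degeneration.

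Finally we consider real polarizations.
By a {\it singular Lagrangian fibration} we mean a continuous surjection $\mu$ from $X$ to a metric space $(B,d_B)$ with the following property.
There is an open subset $B_0\subset B$, which is a smooth $n$-manifold, such that $\mu$ is a smooth bundle with connected Lagrangian fibers over $B_0$, and $\mu^{-1}(B_0)$ has full measure.
The remaining fibers are arbitrary.

\begin{thm}\label{thm:sep}
Assume \eqref{eq:ric}, and let $\mu$ be a singular Lagrangian fibration with
\begin{equation}\label{eq:collapse}
d_B(\mu(x),\mu(y))\le d(x,y)\le D\,d_B(\mu(x),\mu(y))+\eta
\end{equation}
for all $x,y\in X$, where $D\ge1$ and $\eta>0$. Then for $i\ne j$,
\[
d(b_i,b_j)\ge c(n,D)\min\left\{\frac1{k\eta},\ \kappa^{-1/2}\right\}.
\]
\end{thm}

This is an uncertainty principle: fibers of size $\eta$ force the quantum states to be $1/(k\eta)$ apart.
If $\eta$ and the Ricci lower bound tend to $0$ along the sequence in Theorem \ref{thm:conv}, with $D$ fixed, then every $P^a$ has rank one.
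For an adiabatic limit we obtain the following.

\begin{cor}\label{cor:adiabatic}
Let $\mu\colon X\to B$ be a singular Lagrangian fibration such that smooth functions on $B_0$ are locally Lipschitz for $d_B$.
Let $\{J_s\}_{s>0}$ be compatible complex structures with $\Ric_{g_s}\ge-Ds\,g_s$ and
\[
d_B(\mu(x),\mu(y))\le\sqrt s\,d_{g_s}(x,y)\le D\left(d_B(\mu(x),\mu(y))+s\right).
\]
Fix $k\ge1$.
Every sequence $s\to0$ has a subsequence along which the sections $\theta_j/\|\theta_j\|_{L^2}$ are asymptotically orthonormal, and the push-forwards of their densities converge to the Dirac masses at $N$ distinct points $\beta_j\in B$.
Each $\beta_j$ lying in $B_0$ belongs to $B_k$.
If $B_0=B$, then $\{\beta_j\}=B_k$.
\end{cor}

We mention three things that are not claimed.
We do not treat the positive eigenvalues of $\Delta^k_{\delb}$.
Theorem \ref{thm:main}~(2) holds in the mean, so it does not contain the pointwise partial $C^0$ estimate.
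Corollary \ref{cor:adiabatic} does not decide which singular fibers carry a state.

Now we describe the proof of Theorem \ref{thm:main}, taking $k=1$.
The usual weighted estimates for $\delb$, as in \cite{Ch,Del,MM}, give only exponential decay, since they see only the unit scale.
To see a scale $r\gg1$ one would like to use the root $L^{1/r^2}$, which does not exist.
However, the density $|s|^{2/r^2}$ exists for every holomorphic section $s$, and H\"ormander's estimate holds for it at scale $r$.
We maximize over $s$ the concentration of this density near a given point.
The Euler-Lagrange equation is an orthogonality relation, and it forces the maximizer to decay exponentially at scale $r$.
It follows that a weight of slope $r$ can move the maximum of a section only a distance $O(r)$ from $\cB_1$.
This statement, for all $r$, is the Gaussian bound.

The pseudonorms $\int|s|^{2\epsilon}$ and their extremal sections go back to Narasimhan and Simha \cite{NS}; see also \cite{BP}.
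Lemma \ref{lem:weight} is a variant of an estimate of Berndtsson and Charpentier \cite{BC}.
Fekete configurations and their Lagrange sections were studied for a fixed metric and $k\to\infty$ in \cite{BBW,LO}.
The proof of Theorem \ref{thm:sep} uses the cross product structure of maps to $S^2$, familiar from the theory of harmonic maps \cite{He}.

The paper is organized as follows.
Section \ref{sec:set} fixes the notation and collects the standard estimates.
Section \ref{sec:gauss} contains the main argument and the proof of Theorem \ref{thm:main}.
Theorems \ref{thm:theta} and \ref{thm:conv} are proved in Section \ref{sec:conv}, and Theorem \ref{thm:sep} and its corollary in Section \ref{sec:fib}.
Section \ref{sec:ex} gives examples.

\section{Settings}\label{sec:set}

\subsection{Normalization}
Replacing $(\omega,L)$ by $(k\omega,L^k)$, we may assume $k=1$, and we drop the index $k$.
Then $\kappa\le c_0:=10^{-5}/n$.
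We call a number $r$ {\it admissible} if $r\ge1$ and $\kappa r^2\le c_0$.

We write $\Delta$ for the trace of the Hessian on functions.
Our conventions give $|\delb f|^2=\frac12|df|^2$ for real $f$, and
\[
2\|\delb\varphi\|_{L^2}^2=\|\nabla\varphi\|_{L^2}^2-n\|\varphi\|_{L^2}^2
\]
for sections $\varphi$ of $L$.
So the inequality defining $\cB$ reads $\|\delb\varphi\|^2\le\frac18\|\varphi\|^2$.

A {\it peak point} is a point at which the norm of some nonzero holomorphic section attains its maximum over $X$.
Let $\Lambda$ be the set of peak points.

\subsection{Comparison geometry}
The following results of Bishop-Gromov, Buser, Li-Schoen and Li-Yau can be found in \cite{LY,SC}.

\begin{fact}\label{fact:comp}
Let $r>0$ and $\kappa r^2\le c_0$.
\begin{enumerate}
\item $\Vol B(x,tr)\le t^{2n}e^{t/200}\,\Vol B(x,r)$ for $t\ge1$.
\item $\int_{B(x,r)}|f-\bar f|^2\le Cr^2\int_{B(x,r)}|df|^2$, where $\bar f$ is the mean of $f$ over $B(x,r)$.
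\item If $f\ge0$ is continuous and $\Delta f\ge-2nr^{-2}f$ weakly on $B(x,r)$, then $f(x)$ is at most $C$ times the mean of $f$ over $B(x,r)$.
\end{enumerate}
\end{fact}

From (1) we get, for $\gamma\ge1/50$,
\begin{equation}\label{eq:vol}
\begin{gathered}
\Vol B(x,r)\le Ce^{d(x,y)/100r}\,\Vol B(y,r),\\
\int_Xe^{-\gamma d(x,\cdot)/r}\le C\,\Vol B(x,r).
\end{gathered}
\end{equation}

\begin{fact}\label{fact:heat}
Let $p_t$ be the kernel of $H_t=e^{t\Delta}$. If $\kappa t\le1$, then
\[
p_t(x,y)\ge\frac{e^{-Cd(x,y)^2/t}}{C\,\Vol B(x,\sqrt t)},\qquad
p_t(x,y)+\sqrt t\,|\nabla_yp_t(x,y)|\le\frac{Ce^{-d(x,y)^2/Ct}}{\Vol B(x,\sqrt t)} .
\]
In particular $|\nabla H_tf|\le Ct^{-1/2}\sup|f|$ and $H_t(d(x,\cdot)^2)(x)\le Ct$.
\end{fact}

\subsection{Holomorphic sections}

\begin{lem}\label{lem:basic}
Let $s$ be a holomorphic section of $L$.
\begin{enumerate}
\item For admissible $r$, the value $|s(x)|^{2/r^2}$ is at most $C$ times the mean of $|s|^{2/r^2}$ over $B(x,r)$. Here $s$ need only be defined on this ball.
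\item $\sup|\nabla s|\le C\sup|s|$.
\item If $|s(p)|=\sup|s|=1$, then $u=-\log|s|^2\ge0$ satisfies $H_tu(p)\le2nt$.
If moreover $\kappa R^2\le1$ and $d(x,p)\le AR$, then the mean of $u$ over $B(x,R)$ is at most $C(n,A)R^2$.
\end{enumerate}
\end{lem}

\begin{proof}
The Poincar\'e-Lelong formula gives $\Delta\log|s|^2\ge-2n$.
Hence $\Delta|s|^{2/r^2}\ge-2nr^{-2}|s|^{2/r^2}$, and (1) follows from Fact \ref{fact:comp}.
It also gives the first claim in (3), and the second follows from the lower bound for $p_{R^2}$.

The curvature of $L$ is parallel, so the Bochner formula gives $\Delta|\nabla s|^2\ge-C|\nabla s|^2$.
We also have $\Delta|s|^2=2|\nabla s|^2-2n|s|^2$.
Then (2) follows from the maximum principle for $|\nabla s|^2+C|s|^2$.
\end{proof}

\begin{fact}[H\"ormander, Demailly \cite{Dem}]\label{fact:hormander}
Give $L$ a singular hermitian metric whose curvature current $\Theta$ satisfies $\Theta+\Ric(\omega)\ge\gamma\omega$ with $\gamma>0$.
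For every $\delb$-closed $L$-valued $(0,1)$-form $\alpha$ of finite norm there is a section $v$ with $\delb v=\alpha$ and $\|v\|^2\le\gamma^{-1}\|\alpha\|^2$.
The $L^2$ norms are taken with respect to the singular metric.
\end{fact}

For the metric $h$ itself we may take $\gamma=1/2$.
Hence the spectrum of $\Delta_{\delb}$ lies in $\{0\}\cup[1/2,\infty)$.
If $N=0$, it follows that $\cB$ is empty and Theorem \ref{thm:main} is trivial.
So we assume $N\ge1$ from now on.

\section{The Gaussian localization}\label{sec:gauss}

In Subsection \ref{sub:weight} we prove a weighted estimate at an arbitrary admissible scale.
In Subsection \ref{sub:ext} we apply it to the solution of an extremal problem.
Theorem \ref{thm:main} is deduced in Subsection \ref{sub:loc}.

\subsection{A weighted estimate}\label{sub:weight}
Fix an admissible $r$ and a nonzero holomorphic section $s$, and put $\epsilon=r^{-2}$.
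Consider the Hilbert space of measurable sections $v$ of $L$ with
\[
\|v\|_s^2:=\int_X|v|^2|s|^{2\epsilon-2}<\infty .
\]
Its holomorphic elements form a finite dimensional subspace $\cO_s$, which contains $s$.
Let $P$ be the orthogonal projection onto $\cO_s$.
For $r=1$ these are the usual $L^2$ space and the Bergman projection.

The singular metric $h|s|^{2\epsilon-2}$ has local weight $\epsilon\phi+(1-\epsilon)\log|\tilde s|^2$, where $\phi$ is the local weight of $h$ and $\tilde s$ is the holomorphic function representing $s$.
Its curvature is therefore at least $\epsilon\omega$.
Since $\kappa\le\epsilon/2$, Fact \ref{fact:hormander} gives
\begin{equation}\label{eq:gap}
\|v-Pv\|_s\le\sqrt2\,r\,\|\delb v\|_s
\end{equation}
for every Lipschitz section $v$ of finite norm.

\begin{lem}\label{lem:weight}
Let $v$ be a Lipschitz section of finite norm which is orthogonal to $\cO_s$.
Let $\psi$ be a real function with Lipschitz constant at most $1/(4r)$. Then
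\[
\|e^\psi v\|_s\le4r\,\|e^\psi\delb v\|_s .
\]
\end{lem}

\begin{proof}
We have $\sqrt2\,r|\delb\psi|\le\frac14$.
So \eqref{eq:gap} gives $\|\tau'-P\tau'\|_s\le\frac14\|\tau'\|_s$ for all $\tau'\in e^{-\psi}\cO_s$.
Hence $P\colon e^{-\psi}\cO_s\to\cO_s$ is injective, and it is bijective because the dimensions agree.
By Pythagoras' theorem, every $\tau\in\cO_s$ is therefore within $\frac13\|\tau\|_s$ of $e^{-\psi}\cO_s$.

The section $e^\psi v$ is orthogonal to $e^{-\psi}\cO_s$, so $\|P(e^\psi v)\|_s\le\frac13\|e^\psi v\|_s$.
Applying \eqref{eq:gap} to $e^\psi v$, we get
\[
\|e^\psi v\|_s\le\tfrac13\|e^\psi v\|_s+\tfrac14\|e^\psi v\|_s+\sqrt2\,r\,\|e^\psi\delb v\|_s .
\]
The claim follows since $12\sqrt2/5<4$.
\end{proof}

\subsection{An extremal problem}\label{sub:ext}

\begin{prop}\label{prop:ext}
There is a constant $C_1=C_1(n)$ with the following property.
Let $r$ be admissible and $x\in X$.
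Suppose that a nonzero holomorphic section $s$ satisfies
\begin{equation}\label{eq:tilt}
|s(y)|^2\le|s(x)|^2e^{r\,d(x,y)/16}\qquad\text{for all }y\in X.
\end{equation}
Then there is a holomorphic section $\sigma$ with $\sup|\sigma|=1$ such that
\begin{gather}
\int_Xe^{d(x,\cdot)/4r}|\sigma|^{2/r^2}\le C\int_X|\sigma|^{2/r^2},\label{eq:extint}\\
|\sigma(y)|^2\le\exp\left(\frac r5\left(C_1r-d(x,y)\right)\right)\qquad\text{for all }y\in X.\label{eq:extpt}
\end{gather}
In particular $d(x,\Lambda)\le C_1r$.
\end{prop}

\begin{proof}
Put $\epsilon=r^{-2}$ and $w=e^{-d(x,\cdot)/8r}$. The function
\[
\Phi(\tau)=\frac{\int_Xw^2|\tau|^{2\epsilon}}{\int_Xw\,|\tau|^{2\epsilon}}
\]
is continuous on the projective space of $H^0(X,L)$.
Let $\sigma$ be a maximizer with $\sup|\sigma|=1$.
Put $\lambda=\Phi(\sigma)$, and let $m$ be the measure with density $|\sigma|^{2\epsilon}$.

First we bound $\lambda$ from below.
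By \eqref{eq:tilt} we have $w|s|^{2\epsilon}\le|s(x)|^{2\epsilon}e^{-d(x,\cdot)/16r}$.
So by \eqref{eq:vol} the denominator of $\Phi(s)$ is at most $C|s(x)|^{2\epsilon}\Vol B(x,r)$.
By Lemma \ref{lem:basic}~(1), the numerator is at least $c|s(x)|^{2\epsilon}\Vol B(x,r)$.
Thus $\lambda\ge c$.

Next we derive the Euler-Lagrange equation.
Let $\tau\in\cO_\sigma$, so that $f=\tau/\sigma$ belongs to $L^2(m)$.
For all $z\in\C$ we have
\[
\left||1+z|^{2\epsilon}-1-2\epsilon\,\mathrm{Re}\,z\right|\le C|z|^2 .
\]
Hence we may differentiate $\Phi(\sigma+t\tau)$ under the integral signs at $t=0$.
Doing so for $\tau$ and for $\sqrt{-1}\tau$, we obtain
\[
\int_Xw(w-\lambda)f\,dm=0 .
\]
This says that $v=w(w-\lambda)\sigma$ is orthogonal to $\cO_\sigma$ for the norm $\|\cdot\|_\sigma$.

We apply Lemma \ref{lem:weight} to $v$ with $e^\psi=w^{-2}$.
Since $|\delb(w^2-\lambda w)|\le(2w^2+\lambda w)/(8r)$, it gives
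\[
\|1-\lambda/w\|_{L^2(m)}\le\tfrac12\,\|2+\lambda/w\|_{L^2(m)} .
\]
By the triangle inequality, $\|\lambda/w\|_{L^2(m)}\le4\|1\|_{L^2(m)}$.
Since $\lambda\ge c$, this is \eqref{eq:extint}.

By \eqref{eq:extint}, at least half of the mass of $m$ lies in $B(x,Cr)$.
As $|\sigma|\le1$, we get $m(X)\le C\,\Vol B(x,r)$.
Lemma \ref{lem:basic}~(1), \eqref{eq:extint} and \eqref{eq:vol} now give
\[
|\sigma(y)|^{2\epsilon}\le C\,\frac{m(B(y,r))}{\Vol B(y,r)}
\le Ce^{-d(x,y)/4r}\,\frac{\Vol B(x,r)}{\Vol B(y,r)}\le Ce^{-d(x,y)/5r}.
\]
Raising this to the power $r^2$ gives \eqref{eq:extpt}.
A maximum point of $|\sigma|$ belongs to $\Lambda$, and by \eqref{eq:extpt} it is within $C_1r$ of $x$.
\end{proof}

Note that \eqref{eq:tilt} can be satisfied at any peak point $x$, for every $r$.

\subsection{Localization to Bohr-Sommerfeld points}\label{sub:loc}

\begin{prop}\label{prop:decay}
For every holomorphic section $s$ with $\sup|s|\le1$ and every $x\in X$,
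\[
|s(x)|^2+V(x)K(x)\le C\min\left\{e^{-d(x,\Lambda)/32},\ e^{-c\,\delta_\kappa(d(x,\Lambda))}\right\}.
\]
\end{prop}

\begin{proof}
Let $r$ be admissible, and let $\tau$ be any nonzero holomorphic section.
The function
\[
\psi(y)=\frac r{32}\left(d(y,\Lambda)-d(x,y)\right)
\]
has Lipschitz constant at most $r/16$.
So $\tau$ satisfies \eqref{eq:tilt} at a maximum point $y_0$ of $|\tau|^2e^\psi$.
By Proposition \ref{prop:ext}, $d(y_0,\Lambda)\le C_1r$.
Comparing the values at $x$ and at $y_0$, we get
\begin{equation}\label{eq:hooke}
|\tau(x)|^2\le\exp\left(\frac r{32}\left(C_1r-d(x,\Lambda)\right)\right)|\tau(y_0)|^2e^{-r\,d(x,y_0)/32}.
\end{equation}

For $\tau=s$, the product of the last two factors is at most $1$.
If $\|\tau\|_{L^2}=1$, then Lemma \ref{lem:basic}~(1) and \eqref{eq:vol} give
\[
|\tau(y_0)|^2\le\frac{C}{V(y_0)}\le\frac{Ce^{d(x,y_0)/100}}{V(x)},
\]
so this product is at most $C/V(x)$.
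Recall that $K(x)$ is the supremum of $|\tau(x)|^2$ over such $\tau$.

The first bound follows by taking $r=1$.
The second follows from the first when $d(x,\Lambda)\le2C_1$.
Otherwise we take $r=\min\{d(x,\Lambda)/2C_1,\ \sqrt{c_0/\kappa}\}$.
\end{proof}

\begin{lem}\label{lem:compare}
If $R_0=R_0(n)$ is large enough, then $\Lambda\subset\cB$, and every point of $\cB$ is within distance $C$ of $\Lambda$.
\end{lem}

\begin{proof}
Let $x\in\Lambda$, and take $\sigma$ from Proposition \ref{prop:ext} with $r=1$.
Let $\chi$ be a $1$-Lipschitz cutoff function, equal to $1$ on $B(x,R_0-2)$ and vanishing outside $B(x,R_0-1)$.
By \eqref{eq:extint},
\[
\|\delb(\chi\sigma)\|^2+\|(1-\chi)\sigma\|^2\le Ce^{-R_0/4}\|\sigma\|^2 .
\]
We fix $R_0$ so large that this implies $\|\delb(\chi\sigma)\|^2\le\frac18\|\chi\sigma\|^2$. Then $x\in\cB$.

Conversely let $x\in\cB$, with corresponding section $\varphi$ of norm $1$.
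By \eqref{eq:gap} with $r=1$, we have $\|P\varphi\|^2\ge\frac34$.
On the other hand,
\[
\|P\varphi\|^2\le\int_{B(x,R_0)}K\le Ce^{-d(x,\Lambda)/32}
\]
by the Cauchy-Schwarz inequality and Proposition \ref{prop:decay}.
Hence $d(x,\Lambda)\le C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Item (1) follows from Proposition \ref{prop:decay}, since $\Lambda\subset\cB$.

For $b\in\Lambda$, take $\sigma$ from Proposition \ref{prop:ext} with $r=1$, and let $p$ be a maximum point of $|\sigma|$.
Then $d(b,p)\le C_1$, and $\|\sigma\|^2\le CV(p)$ by \eqref{eq:extpt} and \eqref{eq:vol}. Hence
\begin{equation}\label{eq:lower}
K\ge c\,|\sigma|^2/V(p).
\end{equation}

In the situation of (2) we have $R\ge1$, and we can choose $b$ with $d(x,p)\le CR$.
Then $V\ge cR^{-2n}V(p)$ on $B(x,R)$.
So (2) follows from \eqref{eq:lower} and Lemma \ref{lem:basic}~(3).

To prove (3), let $E$ be a maximal $1$-separated subset of $\Lambda$.
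By Lemma \ref{lem:compare} and volume doubling, $\#E$ is comparable to $\nu$.
By \eqref{eq:lower} and Lemma \ref{lem:basic}~(1), we have $\int_{B(b,C_1+1)}K\ge c$ for $b\in E$.
These balls have bounded overlap, so $N=\int_XK\ge c\,\#E$.
In the other direction, Proposition \ref{prop:decay} and \eqref{eq:vol} give
\begin{equation}\label{eq:sum}
K(x)\le C\sum_{b\in E}\frac{1}{V(b)}\exp\left(-\left(\tfrac1{32}-\tfrac1{100}\right)d(b,x)\right).
\end{equation}
Each term has integral at most $C$, because $\frac1{32}-\frac1{100}>\frac1{50}$.
Hence $N\le C\,\#E$.
\end{proof}

\section{Convergence of quantum Hilbert spaces}\label{sec:conv}

\subsection{The basis of theta functions}
By Cramer's rule, $|\theta_j(x)|$ is a ratio of two determinants, the numerator being obtained by replacing $b_j$ with $x$.
The maximality of the Fekete configuration gives $\sup|\theta_j|=1$.
So $b_j\in\Lambda$, and every holomorphic section satisfies
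\begin{equation}\label{eq:interp}
\sup|s|\le\sum_j|s(b_j)| .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:theta}]
(1) Let $b\in\Lambda$, and take $\sigma$ from Proposition \ref{prop:ext} with $r=1$.
By \eqref{eq:interp} and \eqref{eq:extpt}, we have $1\le CN\max_je^{-d(b,b_j)/10}$.
So $b$ is within $\ell_0:=C\log(2N)$ of some $b_j$.
Now use Lemma \ref{lem:compare}.

(2) Integrate the bound $|\nabla\theta_j|\le C$ of Lemma \ref{lem:basic}~(2) along the loop.

(3) Put $R=d(b_j,x)$ and $\ell=R/N$.
If $\ell\le4\ell_0+8$, the claim follows from $|\theta_j|\le1$. So assume the contrary.
Divide $[0,R]$ into $N$ intervals of length $\ell$.
The interior of one of them contains none of the numbers $d(b_j,b_i)$. Let $t$ be its midpoint.

Let $\chi$ be a $1$-Lipschitz function which is $0$ where $d(b_j,\cdot)\le t-\frac12$ and $1$ where $d(b_j,\cdot)\ge t+\frac12$.
The support of $d\chi$ is at distance at least $\ell/2-1/2$ from $x$ and from all the $b_i$.
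Hence it is at distance at least $\ell/4$ from $\Lambda$.
By Proposition \ref{prop:decay}, on this support we have
\[
|\theta_j|\le M:=C\exp\left(-cN^{-2}\delta_\kappa(R)\right).
\]

Put $s=P(\chi\theta_j)$ and $v=\chi\theta_j-s$, where $P$ is the Bergman projection.
Let $y$ be $x$ or one of the $b_i$.
Lemma \ref{lem:weight}, with $r=1$ and $\psi=-d(y,\cdot)/8$, gives
\[
\int_{B(y,1)}|v|^2\le C\int_Xe^{-d(y,\cdot)/4}|d\chi|^2|\theta_j|^2\le CM^2V(y).
\]
Since $v$ is holomorphic on $B(y,1)$, it follows that $|v(y)|\le CM$.

The section $\chi\theta_j$ vanishes at every $b_i$, including $b_j$.
So $|s(b_i)|\le CM$ for all $i$, and $\sup|s|\le CNM$ by \eqref{eq:interp}.
Finally, $|\theta_j(x)|=|s(x)+v(x)|\le C(N+1)M$.

(4) Put $R=d(b_i,b_j)$.
Every point is at distance at least $R/2$ from $b_i$ or from $b_j$, so the first inequality follows from (3).
For $i\neq j$, Lemma \ref{lem:basic}~(3) shows that the mean of $-\log|\theta_i\theta_j|^2$ over $B(b_i,R)$ is at most $CR^2$.
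This gives the second inequality.
\end{proof}

\subsection{The compact convergence}
We use the terminology of \cite{KS}, which is reviewed in \cite[Section 3.1]{HY}.
Bounded operators $P_i$ converge {\it compactly} to $P_\infty$ if $P_iv_i\to P_\infty v$ strongly whenever $v_i\to v$ weakly.

The Ricci curvatures of the circle bundles $(S_i,\hat g_i)$ are uniformly bounded below by \cite[Section 3.4]{HY}, and the $S^1$-actions have unit speed.
So for any choice of base points, a subsequence converges in the pointed $S^1$-equivariant measured Gromov-Hausdorff sense, once the measure of the unit ball is normalized to $1$.

\begin{fact}[{\cite[Section 3.3]{HY}, \cite[Theorem 4.9]{Ho}}]\label{fact:strong}
Suppose that we have finitely many sequences of base points, whose mutual distances diverge, and that the corresponding pointed spaces converge.
Then the spectral structures of $\Delta_{\delb}$ converge strongly to the direct sum of the limit spectral structures.
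A sequence of sections which is bounded in $H^{1,2}$ has a subsequence converging strongly in $L^2$ on every ball of fixed radius about the base points.
\end{fact}

In our case the measure is normalized differently at different base points.
This only multiplies the comparison map on each summand by a constant, and both statements are proved one base point at a time.

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Pass to a subsequence along which each distance between two Fekete points either stays bounded or diverges.
This defines the clusters.
Choose a point $b_{i,a}$ in each cluster, and pass to a further subsequence so that Fact \ref{fact:strong} applies.

The spectra lie in $\{0\}\cup[1/2,\infty)$, and this property passes to a strong limit.
Hence $P_i$ is the spectral projection for $(-1/4,1/4]$, and $P_i\to P_\infty:=\bigoplus_aP^a$ strongly.

By Theorem \ref{thm:theta}~(1), the set $\Lambda$ of $X_i$ stays within a bounded distance of the points $b_{i,a}$.
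By \eqref{eq:sum} and \eqref{eq:vol}, the integral of $K$ over the complement of $\bigcup_aB(b_{i,a},R)$ tends to $0$ as $R\to\infty$, uniformly in $i$.
Holomorphic sections satisfy $|s|^2\le K\|s\|^2$ and $\|\nabla s\|^2=n\|s\|^2$.
So by Fact \ref{fact:strong}, every $L^2$-bounded sequence of holomorphic sections has a strongly convergent subsequence.

If $v_i\to v$ weakly, then $P_iv_i\to P_\infty v$ weakly, because the $P_i$ are self-adjoint and converge strongly.
By the previous paragraph this convergence is strong.
Thus $P_i\to P_\infty$ compactly.
Applying the same argument to orthonormal bases of $H^0(X_i,L_i)$ shows that $P_\infty$ has rank $N$.

It remains to show that the rank of $P^a$ is at least the number of Fekete points in the cluster $a$.
Choose $R_i\to\infty$ much smaller than the distances between the clusters.
Let $\chi_i$ be a $1$-Lipschitz cutoff function, equal to $1$ on $B(b_{i,a},R_i)$ and vanishing outside $B(b_{i,a},R_i+1)$.
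For complex numbers $z_j$ indexed by the cluster, put
\[
\varphi_i=V(b_{i,a})^{-1/2}\,\chi_i\sum_{j\in a}z_j\theta_j .
\]
By Proposition \ref{prop:decay} and \eqref{eq:vol}, the $\varphi_i$ are bounded in $L^2$, and $\|\delb\varphi_i\|\to0$.
Evaluating at the Fekete points and using Lemma \ref{lem:basic}~(1), we see that $\|\varphi_i\|/\max|z_j|$ is bounded away from $0$.
Since $\|\varphi_i-P_i\varphi_i\|\to0$, a subsequence of the $\varphi_i$ converges strongly.
The limit lies in the image of $P^a$, and it depends linearly and injectively on $(z_j)$.
\end{proof}

\section{Singular Lagrangian fibrations}\label{sec:fib}

In this section $\mu$ satisfies \eqref{eq:collapse}.
We call a function {\it basic} if it is constant on the fibers of $\mu$.
The idea is that the ratio of two holomorphic sections, viewed as a map to $S^2\subset\R^3$, is almost harmonic as an $\R^3$-valued function at all scales below $1/\eta$.
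It therefore cannot pass from one pole to the other at those scales.

\subsection{A local estimate}
Let $s_1,s_2$ be linearly independent holomorphic sections.
Let $F=[s_1:s_2]$, regarded as a map to the unit sphere in $\R^3$ whose third component is
\[
f=\frac{|s_1|^2-|s_2|^2}{|s_1|^2+|s_2|^2}.
\]
The map $F$ is holomorphic outside an analytic set of complex codimension at least two. There it satisfies
\begin{equation}\label{eq:F}
dF=\pm F\times(dF\circ J),\qquad \Delta F=-|dF|^2F .
\end{equation}
The function $U=-\log\frac12(|s_1|^2+|s_2|^2)$ satisfies
\begin{equation}\label{eq:U}
\Delta U\le2n-c|dF|^2
\end{equation}
as distributions on $X$. In particular $dF\in L^2$.
The exceptional set has zero capacity, so the second equation in \eqref{eq:F} holds weakly on $X$.

\begin{lem}\label{lem:harm}
Let $r\ge\eta$ and $4\kappa r^2\le c_0$.
If $\psi$ is $\ell$-Lipschitz and vanishes outside $B(q,r)$, then
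\[
\left|\int_XdF(\nabla\psi)\right|\le CD\,\ell\,\eta\int_{B(q,5r)}|dF|^2 .
\]
\end{lem}

\begin{proof}
First we approximate $\psi$ by a basic function. Put
\[
\tilde\psi(x)=\inf_{y\in X}\left(\psi(y)+\ell D\,d_B(\mu(x),\mu(y))\right).
\]
By \eqref{eq:collapse}, this function is basic and $\ell D$-Lipschitz, and $\psi-\ell\eta\le\tilde\psi\le\psi$.
So $\hat\psi=\mathrm{sign}(\tilde\psi)\max\{|\tilde\psi|-\ell\eta,0\}$ is basic and $\ell D$-Lipschitz.
It vanishes outside $B(q,r)$, and $|\hat\psi-\psi|\le2\ell\eta$.
By the second equation in \eqref{eq:F},
\[
\left|\int_XdF(\nabla(\psi-\hat\psi))\right|\le2\ell\eta\int_{B(q,r)}|dF|^2 .
\]

Next we approximate $F$.
Let $z_1,z_2,\dots$ be a maximal $\eta$-separated subset of $X$.
Each fiber has diameter at most $\eta$, so it lies in some ball $B(z_\alpha,2\eta)$.
Define $\hat F$ on this fiber to be the mean of $F$ over the first such ball.
Then $\hat F$ is basic and measurable.
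By the Poincar\'e inequality and the bounded overlap of the balls,
\[
\int_{B(q,r)}|F-\hat F|^2\le C\eta^2\int_{B(q,5r)}|dF|^2 .
\]

Take action-angle coordinates $(x,\vartheta)$ over $B_0$.
The volume form is $dx\,d\vartheta$, and
\[
J\nabla\hat\psi=\pm\sum_i\frac{\partial\hat\psi}{\partial x_i}\frac{\partial}{\partial\vartheta^i}.
\]
So $dF(J\nabla\hat\psi)$ has integral zero over almost every regular fiber.
The regular fibers have full measure, hence $\int_X\hat F\times dF(J\nabla\hat\psi)=0$.
By the first equation in \eqref{eq:F},
\[
\left|\int_XdF(\nabla\hat\psi)\right|=\left|\int_X(F-\hat F)\times dF(J\nabla\hat\psi)\right|
\le CD\,\ell\,\eta\int_{B(q,5r)}|dF|^2 . \qedhere
\]
\end{proof}

\subsection{Separation of the Bohr-Sommerfeld points}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
Put $r=d(b_1,b_2)$.
Since $|\theta_1(b_1)|=1$ and $\theta_1(b_2)=0$, Lemma \ref{lem:basic}~(2) gives $r\ge c$.
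We may assume that $\kappa r^2$ is smaller than any given constant depending on $n$, and that $\eta\le r$.
Otherwise the conclusion already holds.

{\it Step 1.}
We find $\delta=\delta(n)\in(0,1)$, holomorphic sections $s_1,s_2$ and points $p_1,p_2$ such that $|s_i(p_i)|=\sup|s_i|=1$, $d(p_1,p_2)\le2r$, and
\begin{equation}\label{eq:poles}
H_{\delta^2r^2}f(p_1)\ge\tfrac12,\qquad H_{\delta^2r^2}f(p_2)\le-\tfrac12 .
\end{equation}
Fix a small $\gamma=\gamma(n)>0$.

Suppose first that $r\le1/\gamma$. Take $s_i=\theta_i$ and $p_i=b_i$.
By Lemma \ref{lem:basic}~(2), we have $f\ge0.9$ on $B(b_1,c)$ and $f\le-0.9$ on $B(b_2,c)$.
So \eqref{eq:poles} holds for small $\delta$, by Fact \ref{fact:heat}.

Suppose next that $r>1/\gamma$.
Apply Proposition \ref{prop:ext} at the peak point $b_i$ with the admissible radius $\gamma r$.
Let $s_i$ be the resulting section and $p_i$ a maximum point of $|s_i|$.
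If $\gamma$ is small, then \eqref{eq:extpt} gives $d(p_i,b_i)\le r/4$ and
\[
|s_2|^2\le e^{-\gamma r^2/20}\qquad\text{on }B(p_1,r/4).
\]
Consider the probability measure with density $p_{\delta^2r^2}(p_1,\cdot)$.
The complement of $B(p_1,r/4)$ has measure at most $C\delta^2$.
By Lemma \ref{lem:basic}~(3), the set where $|s_1|^2\le e^{-\gamma r^2/40}$ has measure at most $80n\delta^2/\gamma$.
Outside these two sets, $|s_2|^2/|s_1|^2\le e^{-1/(40\gamma)}$.
This proves the first inequality in \eqref{eq:poles} when $\gamma$, and then $\delta$, are small.
The second is symmetric.

In both cases $f$ is not constant, so $s_1,s_2$ are linearly independent.

{\it Step 2.}
By Fact \ref{fact:heat}, we can fix $A=A(n)\ge1$ such that
\begin{equation}\label{eq:large}
\left|H_{A^2r^2}f(p_1)-H_{A^2r^2}f(p_2)\right|\le\tfrac12 .
\end{equation}
Let $p$ be $p_1$ or $p_2$, and put $\psi=\int_{\delta^2r^2}^{A^2r^2}p_t(p,\cdot)\,dt$. Then
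\[
H_{A^2r^2}f(p)-H_{\delta^2r^2}f(p)=-\int_Xdf(\nabla\psi).
\]
Take a partition of unity $\{\chi_\alpha\}$, subordinate to balls $B(q_\alpha,r)$, such that $|d\chi_\alpha|\le C/r$ and the balls $B(q_\alpha,5r)$ have bounded overlap.
Let $T=C_2A^2r^2$, where $C_2=C_2(n)$ is large.
By the upper and lower bounds in Fact \ref{fact:heat}, the Lipschitz constant of $\chi_\alpha\psi$ is at most $Cr\,p_t(p,y)$ for every $t\in[T/2,T]$ and $y\in B(q_\alpha,5r)$.
Applying Lemma \ref{lem:harm} to each $\chi_\alpha\psi$, summing, and averaging in $t$, we get
\[
\left|\int_Xdf(\nabla\psi)\right|\le CD\,\eta r\cdot\frac1T\int_0^TH_t(|dF|^2)(p)\,dt .
\]
We have $U\ge0$ and $U(p)\le\log2$.
So \eqref{eq:U} gives
\[
c\int_0^TH_t(|dF|^2)(p)\,dt\le2nT+U(p)-H_TU(p)\le CT .
\]
Therefore $|H_{A^2r^2}f(p)-H_{\delta^2r^2}f(p)|\le CD\eta r$.
Together with \eqref{eq:poles} and \eqref{eq:large}, this yields $1\le\frac12+CD\eta r$, as desired.
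\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:adiabatic}]
We return to the original normalization, and allow constants to depend on everything except $s$.
For small $s$, \eqref{eq:ric} holds with $\kappa=Ds$.
By the Kodaira vanishing theorem, $N$ is the Riemann-Roch number of $L^k$, so it is independent of $s$.

Apply Theorem \ref{thm:sep} with the metric $d_B/\sqrt s$ and $\eta=D\sqrt s$.
It gives $d_{g_s}(b_i,b_j)\ge c/\sqrt s$, and hence $d_B(\mu(b_i),\mu(b_j))\ge c$ for small $s$.
So along a subsequence the $\mu(b_j)$ converge to distinct points $\beta_j$.
By Theorem \ref{thm:theta}~(3),
\[
|\theta_j(x)|^2\le C\exp\left(-c\,d_B(\mu(x),\mu(b_j))^2/s\right).
\]
The diameter of $g_s$ is $O(s^{-1/2})$, so $\|\theta_j\|_{L^2}^2\ge cV_k(b_j)\ge cs^n$ by the Bishop-Gromov inequality.
This proves the concentration at $\beta_j$ and the asymptotic orthonormality.

Suppose $\beta_j\in B_0$.
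The action coordinates near $\beta_j$ have gradient $O(\sqrt s)$ for $g_s$.
So the circles through $b_j$ generated by their Hamiltonian flows have length $O(\sqrt s)$.
By Theorem \ref{thm:theta}~(2), their holonomies tend to $1$. Hence $\beta_j\in B_k$.
If $B_0=B$, then $N=\#B_k$ by \cite{An,FFY}, so all the points of $B_k$ occur.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Flat tori}
Let $X=\R/\Z\times\R/2\pi\Z$ with $g_s=s^{-1}dx^2+s\,d\vartheta^2$ and $\nabla=d-\sqrt{-1}\,x\,d\vartheta$.
The space $H^0(X,L^k)$ is spanned by the theta functions
\[
\sum_{q\in q_0+\Z}\exp\left(-\frac{k(x-q)^2}{2s}+\sqrt{-1}\,kq\vartheta\right),\qquad q_0\in\tfrac1k\Z/\Z .
\]
For small $s$, the function $V_kK_k$ is comparable to $e^{-kd^2}$, where $d$ is the distance to the Bohr-Sommerfeld fibers $x=q_0$.
These fibers are $1/(k\sqrt s)$ apart and have diameter $\pi\sqrt s$.
So the exponent in Theorem \ref{thm:main} and the bound $1/(k\eta)$ in Theorem \ref{thm:sep} are optimal up to the constants.

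\subsection{Calabi-Yau manifolds}
Let $(X,L)$ be a polarized Calabi-Yau manifold with its Ricci-flat metric.
Then $\kappa=0$, and Theorems \ref{thm:main} and \ref{thm:theta} hold for every $k\ge1$.
We have $N\le k^nL^n+n$ by \cite{Fu}, so all the constants are uniform over polarized Calabi-Yau manifolds of given dimension and bounded degree.
Theorem \ref{thm:conv} applies to any sequence of them, after passing to a subsequence on which $N$ is constant.
The sequence need not lie in a one-parameter family, and the degeneration need not be maximal.
Bohr-Sommerfeld points in the singular part of the limit are included.

\subsection{Adiabatic limits}
On $S^2$, with moment coordinate $x\in[0,1]$, consider the metrics
\[
g_s=\frac{dx^2}{\phi_s}+\phi_s\,d\vartheta^2,\qquad \frac1{\phi_s}=\frac1{2x}+\frac1{2(1-x)}+\frac1s .
\]
The function $\phi_s$ is concave, so the curvature is nonnegative.
These metrics satisfy the hypotheses of Corollary \ref{cor:adiabatic}, and so do their products with each other and with the flat tori above.
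In these examples some of the $\beta_j$ are singular values of $\mu$.

In general, a regular Bohr-Sommerfeld fiber occurs among the $\beta_j$ as soon as the family is asymptotically semiflat near it, in the following sense.
Take action-angle coordinates, with the fiber at $x=0$, and a frame of $L^k$ in which $\nabla=d-\sqrt{-1}\,kx_id\vartheta^i$.
Suppose that $T^{0,1}X$ is spanned by the fields $\partial/\partial\vartheta^i+\bar A_{ij}\partial/\partial x_j$, where $A=sA^0(x)+O(s^2)$, the matrix $A^0$ is smooth and symmetric, and $\mathrm{Im}\,A^0>0$.
For a fixed cutoff function $\chi$ equal to $1$ near $0$, the section
\[
\varphi_s=\chi(x)\exp\left(\frac{\sqrt{-1}\,k}{2s}\,{}^tx\,\overline{A^0(0)}^{\,-1}x\right)
\]
satisfies $\|\delb\varphi_s\|=O(\sqrt s)\|\varphi_s\|$.
By Fact \ref{fact:hormander} it is close to a holomorphic section, which then concentrates on this fiber.

If this holds near every regular Bohr-Sommerfeld fiber, then the limit of $H^0(X_{J_s},L^k)$ in Corollary \ref{cor:adiabatic} has exactly one dimension for each of them.
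It has no contribution from the other regular fibers, and at most one dimension for each singular fiber.

\end{document}
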